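\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{exa}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\U}{\mathcal U}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\rank}{rank}

\title{Branch points and least dilatation of quasiregular maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $f$ be a quasiregular map in dimension $n\ge 3$ with nonempty branch set. Martio's conjecture predicts that the inner dilatation of $f$ is at least $2$, its value for the winding map. We show that the corresponding statement for the linear dilatation is false for every $n\ge3$, and that in high dimensions the linear dilatation can be arbitrarily close to $\sqrt2$. In the other direction, we prove the sharp inequality $K_O(f)K_I(f)\ge m^n$ for maps with a flat branch point of order $m$. For such maps this determines the least outer and maximal dilatations, and shows that the limit $\sqrt2$ cannot be lowered.
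\end{abstract}

\maketitle

\section{Introduction}

Let $n\ge3$ and let $A$ be an $n\times n$ matrix with $\det A>0$. Write $\|A\|$ and $\ell(A)$ for its largest and smallest singular values. The \textit{outer}, \textit{inner} and \textit{linear dilatations} of $A$ are
$$K_O(A):=\frac{\|A\|^n}{\det A},\qquad K_I(A):=\frac{\det A}{\ell(A)^n},\qquad H(A):=\frac{\|A\|}{\ell(A)}.$$
A continuous nonconstant map $f\in W^{1,n}_{\rm loc}(\Omega,\R^n)$ on a domain $\Omega\subset\R^n$ is \textit{quasiregular} if $\|Df\|^n\le C\det Df$ almost everywhere, for some constant $C$. Then $\det Df>0$ almost everywhere. We denote by $K_O(f)$, $K_I(f)$, $H(f)$ the essential suprema of the three dilatations of $Df$, and by $K(f):=\max\{K_O(f),K_I(f)\}$ the \textit{maximal dilatation}. The \textit{branch set} $B_f$ consists of the points where $f$ is not a local homeomorphism.

Gol'dshtein \cite{gol} and Martio, Rickman and V\"ais\"al\"a \cite{mrv} proved that $B_f$ is empty when the dilatation is close enough to $1$, and Rajala \cite{raj} made this quantitative. The exact threshold is not known. The expected extremal is the winding map
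$$(re^{i\theta},z)\mapsto (re^{2i\theta},z)$$
of $\C\times\R^{n-2}$, which has $K_I=H=2$. Martio's conjecture asserts that $K_I(f)\ge2$ whenever $B_f\neq\emptyset$. It is known to hold if $B_f$ contains a rectifiable arc (see \cite{ric}, Chapter III), if $f$ has bounded length distortion \cite{klt}, and under an integrability condition on the reciprocal of the Jacobian \cite{ten}. These sharp results all concern the inner dilatation. This paper deals with the same extremal problem for the other three.

For the linear dilatation, which is the one occurring in the metric definition of quasiconformality, we show that the winding map is not extremal. In every dimension $n\ge3$ there is a Lipschitz quasiregular map with $B_f\ne\emptyset$ and $H(f)<2$. Given $\varepsilon>0$, one can even have $H(f)<\sqrt2+\varepsilon$ when $n$ is large (Theorem \ref{thm_linear}). The construction rests on Iwaniec's discovery \cite{iw} that $H$ is not rank-one convex; see also \cite{gi}, \cite{hm}. We iterate this effect, spending one new coordinate at each step.

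We also obtain matching lower bounds for maps with a flat branch point of order $m$ (Definition \ref{def_flat}). Such a point exists, for instance, if the local index is at least $m$ along a $C^1$ submanifold of codimension two which is mapped into another one. For these maps we prove that $K_O(f)K_I(f)\ge m^n$ (Theorem \ref{thm_product}). Hence the least outer dilatation is $m$ and the least maximal dilatation is $m^{n/2}$ (Corollary \ref{cor_least}). Moreover $H(f)\ge m^{n/(2n-2)}$, and our examples show that this bound is asymptotically exact as $n\to\infty$, and has the right exponent as $m\to\infty$.

We do not prove Martio's conjecture itself, and we do not know whether the flatness hypothesis can be removed from the lower bounds. Its removal from Theorem \ref{thm_product} would imply the conjecture.

We identify $\R^n$ with $\C\times\R^{n-2}$, write its points as $(w,z)$, and put $L:=\{0\}\times\R^{n-2}$. The letter $m$ denotes an integer $\ge2$. For $1/m\le\kappa\le1$ set
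$$W_\kappa(re^{i\theta},z):=(\kappa re^{im\theta},z).$$
Outside $L$, the singular values of $DW_\kappa$ are $\kappa,m\kappa,1,\dots,1$. Therefore
\begin{equation}\label{eq_winding}
K_O(W_\kappa)=m^{n-1}\kappa^{n-2},\qquad K_I(W_\kappa)=m\kappa^{2-n},\qquad H(W_\kappa)=m.
\end{equation}
The \textit{tangent cone} of a set $Y\subset\R^n$ at $y\in\overline Y$ is the set of limits of sequences $(y_j-y)/R_j$ with $y_j\in Y$, $y_j\to y$ and $R_j>0$.

Our reference for quasiregular maps is \cite{ric}. We use the following standard facts.
\begin{itemize}
\item A quasiregular map is discrete and open. Its local index $i(x,f)$ is a positive integer, which is at least $2$ exactly on $B_f$. The topological degree at a value is the sum of the indices of its preimages.
\item If a nonconstant map $F$ is a locally uniform limit of quasiregular maps with $K_O\le a$ and $K_I\le b$, then $F$ is quasiregular with $K_O(F)\le a$ and $K_I(F)\le b$ (\cite{ric}, Section VI.8).
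\item For each $x_0\in\Omega$ there are $t_j\to0^+$ and $R_j>0$ such that the maps $x\mapsto (f(x_0+t_jx)-f(x_0))/R_j$ converge locally uniformly on $\R^n$ to a nonconstant map \cite{gmrv}.
\end{itemize}

\section{Laminations of matrices}

Let $\U_0$ be a bounded open set of $n\times n$ matrices. Define $\U_{j+1}$ to be the union of the segments $[P,Q]$ with $P,Q\in\U_j$ and $\rank(P-Q)\le1$. The sets $\U_j$ are open, increase with $j$, and lie in the convex hull of $\U_0$. Denote by $\mathcal F_j$ the class of Lipschitz maps $v:\R^n\to\R^n$ which, on some open set of full measure, are $C^1$ and satisfy $Dv\in\U_j$.

The first lemma is the basic step of convex integration, due to Gromov \cite{gr} and to M\"uller and \v Sver\'ak \cite{ms}. We include a proof of the form that we need.

\begin{lem}\label{lem_integration}
For $v\in\mathcal F_{j+1}$ and $\varepsilon>0$ there is $u\in\mathcal F_j$ such that $|u(x)-v(x)|\le\varepsilon\dist(x,L)$ for all $x\in\R^n$.
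\end{lem}

\begin{proof}
We begin with a local modification. Suppose that $v$ is $C^1$ near $x$ and $Dv(x)\in\U_{j+1}$. Write $Dv(x)=\lambda P+(1-\lambda)Q$, where $P,Q\in\U_j$, $0\le\lambda\le1$, $P-Q=a\otimes b$ and $|b|=1$. Choose $\delta>0$ so that the balls of radius $2\delta$ about $P$ and $Q$ lie in $\U_j$. The $2\delta$-neighborhood of $[P,Q]$ then lies in $\U_{j+1}$.

Let $B$ be any ball centered at $x$ on which $\|Dv-Dv(x)\|<\delta$. Take $\chi\in C_c^\infty(B)$ with $0\le\chi\le1$, equal to $1$ on a ball of volume $\frac34|B|$. Take a smooth periodic function $h$ with $-\lambda\le h'\le1-\lambda$, such that $h'$ equals one of these two bounds on at least $9/10$ of a period. The map
$$y\mapsto v(y)+\tau\chi(y)\,h(b\cdot y/\tau)\,a$$
has differential $Dv+\chi h'\,(P-Q)+O(\tau)$. For small $\tau>0$, this differential lies in $\U_{j+1}$ on all of $B$, and in $\U_j$ on an open set of measure greater than $|B|/2$. The modification is supported in $B$ and is uniformly as small as we wish.

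Now cover almost all of $\R^n$ by countably many disjoint open cubes, whose closures miss $L$ and lie in the open set where $v$ is $C^1$ with $Dv\in\U_{j+1}$. Fix one such cube $\Delta$. Starting from $v_0:=v$ and $Z_0:=\emptyset$, we construct maps $v_i$ and increasing sets $Z_i\subset\Delta$, each a finite union of closed balls, such that $v_i$ is $C^1$ on $\Delta$, with $Dv_i\in\U_{j+1}$ on $\Delta$ and $Dv_i\in\U_j$ on $Z_i$.

Given $v_i$ and $Z_i$, Vitali's theorem provides finitely many disjoint balls which fill half the measure of $\Delta\setminus Z_i$ and in which the local modification of $v_i$ is possible. Performing these modifications gives $v_{i+1}$, and we may require
$$|v_{i+1}-v_i|\le2^{-i-1}\varepsilon\dist(\Delta,L).$$
We can then choose $Z_{i+1}$ with $|\Delta\setminus Z_{i+1}|\le\frac78|\Delta\setminus Z_i|$. The maps $v_i$ converge uniformly, and the limit equals $v_i$ on $Z_i$.

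Let $u$ be the map obtained by doing this in every cube. After any finite number of modifications we have a Lipschitz map with constant at most $\sup_{A\in\U_0}\|A\|$, so $u$ is Lipschitz. It is $C^1$ with $Du\in\U_j$ on the interiors of all the sets $Z_i$, whose union has full measure. The bound on $|u-v|$ is clear.
\end{proof}

We say that a matrix \textit{splits into} $A_+$ and $A_-$ if it equals $\frac12(A_++A_-)$ and $\rank(A_+-A_-)\le1$. The next two lemmas provide splittings of $3\times3$ matrices. For $\Phi(p,q)=q/p$, the first one is essentially the observation of \cite{iw}.

\begin{lem}\label{lem_small}
Let $\Phi$ be a smooth function on $\{(p,q):0<p<q\}$ with $\Phi_p<0<\Phi_q$. Let $\mathcal C$ be a compact subset of this domain and let $\gamma>1$. There is $\delta>0$ such that, for every $(p,q)\in\mathcal C$, the matrix $\diag(p,1,q)$ splits into two matrices of positive determinant, each having singular values $p',x',q'$ with
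$$p'<q',\qquad \frac{p'}p,\ x',\ \frac{q'}q\in(\gamma^{-1},\gamma),\qquad \Phi(p',q')\le\Phi(p,q)-\delta.$$
\end{lem}

\begin{proof}
For $c>0$ put $\alpha:=-c/\Phi_p(p,q)$, $\beta:=c/\Phi_q(p,q)$ and $u:=(\sqrt\alpha,1,\sqrt\beta)$. Consider
$$S_t:=\diag(-p,1,-q)+t\,u\otimes u,\qquad A_t:=S_t\,\diag(-1,1,-1).$$
Then $A_0=\diag(p,1,q)$ splits into $A_t$ and $A_{-t}$. The singular values of $A_t$ are the absolute values of the eigenvalues of the symmetric matrix $S_t$.

The eigenvalues $(\lambda_1,\lambda_2,\lambda_3)=(-p,1,-q)$ of $S_0$ are simple. Hence those of $S_t$ are
$$\lambda_i+t\,u_i^2+t^2u_i^2\sum_{j\ne i}\frac{u_j^2}{\lambda_i-\lambda_j}+O(t^3).$$
For small $t$, the singular values of $A_t$ are therefore $x(t)=1+O(t)$ and
\begin{align*}
p(t)&=p-\alpha t+\alpha t^2\Big(\frac1{1+p}-\frac\beta{q-p}\Big)+O(t^3),\\
q(t)&=q-\beta t+\beta t^2\Big(\frac1{1+q}+\frac\alpha{q-p}\Big)+O(t^3).
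\end{align*}
Since $\alpha\Phi_p=-c$ and $\beta\Phi_q=c$, we obtain
$$\Phi(p(t),q(t))=\Phi(p,q)+t^2\Big(\frac c{1+q}-\frac c{1+p}+O(c^2)\Big)+O(t^3).$$
The error terms are uniform for $(p,q)\in\mathcal C$ and $c\le1$. As $p<q$ on the compact set $\mathcal C$, we can fix $c$ so small that the coefficient of $t^2$ is bounded above by a negative constant. Any sufficiently small $t>0$ now gives the required splitting, with $\delta$ independent of $(p,q)$.
\end{proof}

\begin{lem}\label{lem_large}
Let $0<d_1\le d_2\le d_3$. The matrix $D=\diag(d_1,d_2,d_3)$ splits into two matrices of determinant $\det D$ whose singular values agree, up to an absolute constant factor, with
$$\big(d_1,\sqrt{d_2d_3},\sqrt{d_2d_3}\big)\qquad\text{and}\qquad\big(\sqrt{d_1d_2},\sqrt{d_1d_2},d_3\big)$$
respectively.
\end{lem}

\begin{proof}
Let $N:=(1,\sqrt2,1)\otimes(-1,\sqrt2,-1)$ and $A_\pm:=D^{1/2}(I\pm N)D^{1/2}$. Since $N^2=0$, we have $\det A_\pm=\det D$ and $A_\pm^{-1}=D^{-1/2}(I\mp N)D^{-1/2}$. The entries $(1,1)$ and $(3,3)$ are equal to $0$ in $I+N$ and to $2$ in $I-N$, while the entries $(1,2)$ and $(2,3)$ are nonzero in both. Looking at the largest entries, we find that, up to absolute constant factors,
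$$\|A_+\|\asymp\sqrt{d_2d_3},\qquad \|A_+^{-1}\|\asymp\frac1{d_1},\qquad \|A_-\|\asymp d_3,\qquad \|A_-^{-1}\|\asymp\frac1{\sqrt{d_1d_2}}.$$
This gives the extreme singular values, and the determinant gives the middle ones.
\end{proof}

\section{The product inequality at flat branch points}

In this section we establish the lower bounds.

\begin{dfn}\label{def_flat}
Let $f:\Omega\to\R^n$ be quasiregular. A point $x_0\in\Omega$ is a \textit{flat branch point of order $m$} if there are a set $S\subset\{x:i(x,f)\ge m\}$ containing $x_0$, and linear subspaces $V,V'\subset\R^n$ of dimension $n-2$, such that
\begin{enumerate}
\item $\dist(x_0+tv,S)=o(t)$ as $t\to0^+$, for every $v\in V$;
\item the tangent cone of $f(S)$ at $f(x_0)$ is contained in $V'$.
\end{enumerate}
\end{dfn}

Both conditions hold if $S$ is a $C^1$ submanifold of dimension $n-2$ and $f(S)$ lies in another one. No differentiability of $f$ at $x_0$ is required.

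The main estimate is the next lemma. It uses the fact that, for the metric $|dy|/\dist(y,L)$, the volume form of $\R^n\setminus L$ has a bounded primitive. Such isoperimetric information on the target is a classical source of energy bounds for quasiregular maps; see \cite{gr2}. We keep track of the exact constant and compare it with the best constant in Hardy's inequality for the distance to $L$ (cf.\ \cite{bft}).

\begin{lem}\label{lem_hardy}
Let $Z:=\{(w,z):0<|w|<r_0,\ |z|<r_0\}$, and let $F=(F_1,F_2):Z\to\R^n\setminus L$ be quasiregular. Let $\nu$ be the winding number about $0\in\C$ of the loops $\theta\mapsto F_1(re^{i\theta},z)$. Then $K_O(F)K_I(F)\ge|\nu|^n$.
\end{lem}

\begin{proof}
Put $k:=n-2$ and use coordinates $(\rho e^{i\varphi},\zeta_1,\dots,\zeta_k)$ in the target. The form
$$\omega:=-\rho^{-k}\,d\varphi\wedge d\zeta_1\wedge\dots\wedge d\zeta_k$$
is smooth on $\R^n\setminus L$. It has Euclidean norm $\rho^{1-n}$, and $d\omega$ is $k\rho^{-n}$ times the volume form. Set
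$$\sigma:=\frac{\|DF\|}{|F_1|},\qquad J:=\frac{\det DF}{|F_1|^n}.$$
A matrix $A$ with $\det A>0$ acts on $(n-1)$-forms with norm
$$\frac{\det A}{\ell(A)}=K_I(A)^{1/n}(\det A)^{(n-1)/n}.$$
Thus, almost everywhere,
\begin{equation}\label{eq_pointwise}
\sigma^n\le K_O(F)\,J,\qquad |F^*\omega|\le K_I(F)^{1/n}J^{(n-1)/n}.
\end{equation}

The mollifications of $F$ converge to $F$ locally uniformly and in $W^{1,n}_{\rm loc}$. Hence $d(F^*\omega)=kJ\,dx$ in the sense of distributions. For a nonnegative $\eta\in C_c^\infty(Z)$ we get
$$k\int\eta^nJ=-n\int\eta^{n-1}d\eta\wedge F^*\omega\le nK_I(F)^{1/n}\int|\nabla\eta|\,(\eta^nJ)^{(n-1)/n}.$$
The left-hand side is finite. H\"older's inequality and \eqref{eq_pointwise} therefore give
\begin{equation}\label{eq_upper}
\int\eta^n\sigma^n\le K_O(F)K_I(F)\Big(\frac nk\Big)^n\int|\nabla\eta|^n.
\end{equation}

For almost every $(r,z)$, the map $F$ is absolutely continuous on the circle $\theta\mapsto(re^{i\theta},z)$. Since $|F^*d\varphi|\le\sigma$, we have
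$$2\pi|\nu|\le\int_0^{2\pi}\sigma\,r\,d\theta,\qquad\text{and so}\qquad \int_0^{2\pi}\sigma^n\,d\theta\ge\frac{2\pi|\nu|^n}{r^n}.$$
If $\eta$ does not depend on $\theta$, then \eqref{eq_upper} yields
\begin{equation}\label{eq_hardy}
|\nu|^n\int\frac{\eta^n}{r^n}\le K_O(F)K_I(F)\Big(\frac nk\Big)^n\int|\nabla\eta|^n.
\end{equation}

Choose nonzero, nonnegative functions $\xi\in C_c^\infty(\{|z|<r_0\})$ and $\chi\in C_c^\infty((-2,-1))$. For large $T$ let
$$\eta:=r^{k/n}\,\xi(z)\,\chi(s),\qquad s:=\frac{\log r}T.$$
On the support of $\eta$ we have $r\le e^{-T}$, so
$$|\nabla\eta|\le r^{k/n-1}\Big(\frac kn\,\xi\chi+\frac{\xi|\chi'|}T+e^{-T}|\nabla\xi|\chi\Big).$$
Moreover $r^{k-n}\,r\,dr=T\,ds$. It follows that
$$\frac1T\int\frac{\eta^n}{r^n}=2\pi\iint\xi^n\chi^n\,ds\,dz$$
and
$$\limsup_{T\to\infty}\frac1T\int|\nabla\eta|^n\le2\pi\Big(\frac kn\Big)^n\iint\xi^n\chi^n\,ds\,dz.$$
Substituting in \eqref{eq_hardy} completes the proof.
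\end{proof}

\begin{rem}
The assumption $n\ge3$ enters through $k>0$. In the plane, the conformal map $w\mapsto w^m$ shows that the lemma fails.
\end{rem}

\begin{thm}[Product inequality]\label{thm_product}
If a quasiregular map $f:\Omega\to\R^n$, $n\ge3$, has a flat branch point of order $m$, then
$$K_O(f)K_I(f)\ge m^n.$$
\end{thm}

\begin{proof}
Let $x_0,S,V,V'$ be as in Definition \ref{def_flat}. After rigid motions, $x_0=f(x_0)=0$ and $V=V'=L$. Choose $t_j\to0^+$ and $R_j>0$ so that $f_j(x):=f(t_jx)/R_j$ converges locally uniformly to a quasiregular map $F:\R^n\to\R^n$. Then $K_O(F)\le K_O(f)$ and $K_I(F)\le K_I(f)$. We will show that

(a) $F(L)\subset L$, and $i(x,F)\ge m$ for every $x\in L$;

(b) if $a\in L$ minimizes $i(\cdot,F)$ on $L$, then $F^{-1}(L)$ and $L$ coincide near $a$;

(c) near such a point $a$, the winding number $\nu$ of Lemma \ref{lem_hardy} is $\pm i(a,F)$.

\noindent The theorem then follows from Lemma \ref{lem_hardy}, applied near $a$.

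Let $x\in L$. By condition (1) there are $x_j\to x$ with $t_jx_j\in S$. Thus $F(x)=\lim f(t_jx_j)/R_j$ belongs to the tangent cone of $f(S)$ at $0$, hence to $L$. Take a ball $B$ centered at $x$ such that $x$ is the only preimage of $F(x)$ in $\overline B$. For large $j$,
$$i(x,F)=\deg(F,B,F(x))=\deg(f_j,B,f_j(x_j))\ge i(x_j,f_j)\ge m.$$
This proves (a).

To prove (b), translate along $L$ so that $a=F(a)=0$, and put $\mu:=i(0,F)$. Take a ball $B$ centered at $0$ with $F^{-1}(0)\cap\overline B=\{0\}$, and a ball $B'$ centered at $0$ which misses $F(\partial B)$. For $y\in B'$, the indices of the points of $F^{-1}(y)\cap B$ add up to $\mu$. Every point $x$ of
$$E:=L\cap B\cap F^{-1}(B')$$
has index at least $\mu$, so it is the only preimage of $F(x)$ in $B$. In particular $F|_E:E\to L$ is injective. By invariance of domain, $F(E)\supset L\cap B''$ for a smaller ball $B''$ centered at $0$. Consequently, any point of $B$ which is mapped into $L\cap B''$ lies in $E$. This is (b).

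Finally, consider near $0$ the two homotopies
$$\big(F_1(w,z),\,F_2(tw,z)\big)\qquad\text{and}\qquad\big(F_1(w,tz),\,F_2(0,z)\big),\qquad 0\le t\le1.$$
In each of them, the first component vanishes only for $w=0$, by (b). The second then vanishes only for $z=0$. So $F$ has the same local degree at $0$ as the product map $(F_1(w,0),F_2(0,z))$. The first factor has local degree $\nu$. The second is injective near $0$ and has local degree $\pm1$. This gives (c).
\end{proof}

\begin{cor}\label{cor_least}
Let $a,b\ge1$. There is a quasiregular map in dimension $n\ge3$ with a flat branch point of order $m$, $K_O\le a$ and $K_I\le b$ if and only if
$$a\ge m,\qquad b\ge m,\qquad ab\ge m^n.$$
In particular, among maps with such a point, the least outer dilatation is $m$ and the least maximal dilatation is $m^{n/2}$. All these maps satisfy
$$H(f)\ge m^{n/(2n-2)}.$$
\end{cor}

\begin{proof}
Comparison of singular values gives $K_I\le K_O^{n-1}$, $K_O\le K_I^{n-1}$ and $K_O,K_I\le H^{n-1}$. All the lower bounds thus follow from Theorem \ref{thm_product}. Conversely, by \eqref{eq_winding}, the pair $(K_O(W_\kappa),K_I(W_\kappa))$ runs through the whole arc $\{ab=m^n,\ a\ge m,\ b\ge m\}$ as $\kappa$ runs through $[1/m,1]$.
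\end{proof}

\begin{rem}
The bound $K_I(f)\ge m$ is classical, and holds as soon as the index is at least $m$ along a rectifiable arc (\cite{ric}, Chapter III). Theorem \ref{thm_product} adds that, at a flat branch point, $K_I(f)=m$ is possible only if $K_O(f)=m^{n-1}$.
\end{rem}

\section{Branched maps with small linear dilatation}

For a single matrix we have $K_O(A)K_I(A)=H(A)^n$, and all the maps $W_\kappa$ have linear dilatation $m$. In view of Theorem \ref{thm_product}, one might therefore expect $H(f)\ge m$. This fails, because the outer and inner dilatations can be large at different points.

\begin{dfn}
We denote by $h(n,m)$ the infimum of $H(f)$ over all quasiregular maps $f:\R^n\to\R^n$ with a flat branch point of order $m$.
\end{dfn}

For $M>1$, let $\U_0(M)$ be the set of matrices $A$ such that $\det A>0$, $H(A)<M$, and all singular values of $A$ lie in $(1/m,m)$. Let $\U_j(M)$ be the associated sets of Section 2. They are invariant under left and right multiplication by rotations. By the singular value decomposition, Lemmas \ref{lem_small} and \ref{lem_large} can thus be applied to any three suitable singular values of an $n\times n$ matrix of positive determinant, leaving the others unchanged. Put
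$$s:=\sqrt m,\qquad D_m:=\diag(s^{-1},s,1,\dots,1).$$

\begin{lem}\label{lem_construction}
Suppose that $D_m\in\U_N(M)$ for some $N\ge1$. Then there is a Lipschitz quasiregular map $f:\R^n\to\R^n$ with $H(f)\le M$ which fixes $L$ pointwise and has local index $m$ at every point of $L$. In particular $h(n,m)\le M$.
\end{lem}

\begin{proof}
Let $W:=W_{1/s}$. Outside $L$, the matrix $DW$ has positive determinant and the same singular values as $D_m$, so $W\in\mathcal F_N$. Applying Lemma \ref{lem_integration} $N$ times, we obtain $f\in\mathcal F_0$ with
$$|f(x)-W(x)|\le\frac1{2s}\dist(x,L)=\frac12\dist(W(x),L).$$
Almost everywhere, $\det Df>0$ and $H(Df)<M$. Hence $f$ is quasiregular and $H(f)\le M$. Every map $(1-t)W+tf$, $0\le t\le1$, is the identity on $L$ and sends $\R^n\setminus L$ into itself. Therefore $i(x,f)=i(x,W)=m$ for $x\in L$.
\end{proof}

\begin{thm}\label{thm_linear}
Let $n\ge3$ and $m\ge2$. Then
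\begin{enumerate}
\item $m^{n/(2n-2)}\le h(n,m)<m$;
\item for fixed $m$, we have $h(n,m)\to\sqrt m$ as $n\to\infty$;
\item for fixed $n$, we have $\log h(n,m)/\log m\to n/(2n-2)$ as $m\to\infty$.
\end{enumerate}
The upper bounds are obtained with Lipschitz maps. In particular, for every $n\ge3$ there is a Lipschitz quasiregular map $f:\R^n\to\R^n$ with $B_f\ne\emptyset$ and $H(f)<2$.
\end{thm}

\begin{proof}
The lower bounds come from Corollary \ref{cor_least}. For the upper bounds we verify the hypothesis of Lemma \ref{lem_construction}.

(1) Apply Lemma \ref{lem_small} with $\Phi(p,q)=q/p$, $\mathcal C=\{(s^{-1},s)\}$ and $1<\gamma<\sqrt s$. Then $D_m$ splits into two matrices whose singular values $p',q',x',1,\dots,1$ satisfy
$$\frac1m<p'<\frac1\gamma<x'<\gamma<q'<m,\qquad \frac{q'}{p'}\le m-\delta.$$
Both have linear dilatation at most $m-\delta$. So $D_m\in\U_1(m-\delta/2)$.

(2) Let $M>s$. Choose $\Lambda$ large and $\gamma\in(1,s)$ close to $1$, so that $s_1:=2^{1/\Lambda}s$ satisfies $s_1<m$ and $\gamma s_1<M$. Let $\delta$ be given by Lemma \ref{lem_small} for this $\gamma$ and for
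$$\Phi(p,q):=p^{-\Lambda}+q^\Lambda,\qquad \mathcal C:=[s_1^{-1},\gamma^{-1}]\times[\gamma,s_1].$$
Fix an integer $N>2s^\Lambda/\delta$. None of these choices depends on $n$. We prove that $D_m\in\U_N(M)$ whenever $n\ge N+2$.

For $0\le i\le N$, let $\mathcal A_i$ be the set of matrices of positive determinant whose singular values can be listed as $p,q,x_1,\dots,x_{n-2}$ in such a way that
\begin{itemize}
\item $p<q$ and $\Phi(p,q)\le2s^\Lambda-i\delta$;
\item all $x_j$ lie in $(\gamma^{-1},\gamma)$, and at most $i$ of them differ from $1$.
\end{itemize}
Since $D_m\in\mathcal A_0$, it suffices to show that $\mathcal A_i\subset\U_{N-i}(M)$. We use downward induction on $i$. The set $\mathcal A_N$ is empty, because $\Phi>0$.

Let $i<N$ and $A\in\mathcal A_i$. The bound on $\Phi$ gives $s_1^{-1}\le p<q\le s_1$. If $p\ge\gamma^{-1}$, all singular values of $A$ lie in $[\gamma^{-1},s_1]$. If $q\le\gamma$, they all lie in $[s_1^{-1},\gamma]$. In either case $H(A)\le\gamma s_1<M$ and $A\in\U_0(M)$.

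Otherwise $(p,q)\in\mathcal C$. As $i<n-2$, some $x_j$ equals $1$. Lemma \ref{lem_small}, applied to $p,x_j,q$, splits $A$ into two matrices of $\mathcal A_{i+1}$. Hence $A\in\U_{N-i}(M)$, and the induction is complete.

(3) Fix $0<\varepsilon<1$. To a matrix of determinant $1$ with singular values $\sigma_1,\dots,\sigma_n$, associate the numbers $l_i:=\log\sigma_i/\log m$. Their sum is $0$, and for $D_m$ we have
$$\sum|l_i|=1,\qquad\sum l_i^2=\frac12.$$
Starting with $D_m$, split repeatedly by the following rule. If some $l_j$ is at distance at least $\varepsilon$ from both $\min l_i$ and $\max l_i$, apply Lemma \ref{lem_large} to the three corresponding singular values. Otherwise stop.

In each of the two new matrices, two of the $l_i$ at distance at least $\varepsilon$ are replaced by their average, up to an error $O(1/\log m)$ in three coordinates. Exact averaging does not increase $\sum|l_i|$, and decreases $\sum l_i^2$ by at least $\varepsilon^2/2$. Fix an integer $N>2/\varepsilon^2$. If $m$ is large, then during the first $N$ steps $\sum|l_i|$ stays at most $1+\varepsilon$, and $\sum l_i^2$ drops by at least $\varepsilon^2/4$ at each step. So every branch of the process stops in fewer than $N$ steps.

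Consider a matrix $A$ at which the process stops, and put $a:=\max l_i$, $b:=-\min l_i$. Then $H(A)=m^{a+b}$. Since $\sum l_i=0$, the sum of any of the $l_i$ has absolute value at most $(1+\varepsilon)/2<1$. In particular, the singular values of $A$ lie in $(1/m,m)$.

Suppose that $a+b>2\varepsilon$. By the stopping rule there is $k$, $1\le k\le n-1$, such that $k$ of the $l_i$ exceed $a-\varepsilon$ and the other $n-k$ are less than $-b+\varepsilon$. Therefore
$$a+b\le\frac{1+\varepsilon}2\Big(\frac1k+\frac1{n-k}\Big)+2\varepsilon\le\frac{(1+\varepsilon)n}{2n-2}+2\varepsilon<\frac n{2n-2}+3\varepsilon.$$
The final bound also holds if $a+b\le2\varepsilon$. Thus, for all large $m$,
$$D_m\in\U_N\big(m^{n/(2n-2)+3\varepsilon}\big).$$
As $\varepsilon$ is arbitrary, (3) follows.
\end{proof}

\begin{rem}
These examples are consistent with Martio's conjecture: by Corollary \ref{cor_least} they have $K_I(f)\ge m$. The exact value of $h(n,m)$ in a fixed dimension is left open.
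\end{rem}

\end{document}
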